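\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EW}{\mathbb{E}_{\rm WP}^g}
\newcommand{\Prob}{\mathrm{Prob}_{\rm WP}^g}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{def*}{Definition}

\begin{document}

\title[Poisson spacings for random surfaces]{Random hyperbolic surfaces of large genus have Poisson spacings in the length spectrum}
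\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed hyperbolic surface of genus $g$ sampled from the Weil-Petersson measure, and a length $L$ with $L/\ln g\to\infty$ and $L\le g^{1-\eps}$. We show that with probability tending to one, the lengths up to $L$ of the primitive closed geodesics, rescaled to have mean spacing one, have the local statistics of a Poisson process. As an application, the prime geodesic theorem holds in almost all short intervals as soon as the expected number of geodesics in the interval tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g\ge2$, and let $\ell_1\le\ell_2\le\cdots$ be the lengths of its unoriented primitive closed geodesics, listed with multiplicity. The number $N(X,L)$ of lengths up to $L$ is asymptotic to $e^L/2L$, so neighboring lengths near $L$ are on average $2Le^{-L}$ apart. The question behind this work is how the lengths are arranged on that scale. Numerical experiments on chaotic systems (e.g.\ see \cite{HS92}) suggest that they are uncorrelated, as the primes are under the Hardy-Littlewood conjectures \cite{Gal76}. This cannot be true on every surface: multiplicities are always unbounded \cite{Ran80}, and they are exponentially large on arithmetic surfaces (e.g.\ see \cite{LS94}). We therefore take $X$ at random with respect to the Weil-Petersson probability measure $\Prob$ on the moduli space $\M_g$. Mirzakhani and Petri \cite{MP19} proved that as $g\to\infty$, the lengths in any \emph{fixed} bounded interval converge to a Poisson process with intensity
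\[\rho(t)=\frac{\cosh t-1}{t}.\]

We rescale the lengths by setting $U(x)=\int_0^x\rho(t)\,dt$ and $\xi_n=U(\ell_n)$, and we study them up to a length $L=L(g)$ satisfying
\begin{equation}\tag{$\star$}
\frac{L}{\ln g}\to\infty\quad\text{and}\quad L\le g^{1-\eps}\ \text{ for some fixed }\eps\in(0,1).
\end{equation}
Our main result says that the gaps are exponentially distributed.

\begin{theorem}\label{main}
Assume $(\star)$. For all $s>0$ and $\eta>0$,
\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \left|\frac{\#\{n\le N(X,L);\ \xi_{n+1}-\xi_n>s\}}{N(X,L)}-e^{-s}\right|<\eta\right)=1.\]
\end{theorem}

\noindent The proof does not cover $L=O(\ln g)$ or $L\ge g^{1-o(1)}$. In particular it does not decide the corresponding question for almost every surface of a fixed genus.

\begin{rem*}
Under $(\star)$ the number of lengths exceeds every power of $g$, although they are all functions of $6g-6$ parameters. Moreover, when $L/\sqrt g\to\infty$ most of these geodesics are non-simple \cite[Theorem 4]{WX22b}. So the method of \cite{MP19}, which integrates over tuples of disjoint simple curves, is not available.
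\end{rem*}

\subsection*{Related works.} Rudnick \cite{Rud26} and Leung \cite{Leu26} study the variance and the Gaussian fluctuations of geodesic counts in short intervals, letting $g\to\infty$ before the length grows. Huang \cite{Hua26} obtains a Poisson limit for the shortest figure-eight geodesics, whose lengths are close to $\ln g$. On a fixed surface, Pollicott-Sharp \cite{PS06} and Parkkonen-Paulin \cite{PP22} compute pair correlations of lengths on scales much coarser than the mean spacing. Dolgopyat and Jakobson \cite{DJ16} bound the nonzero gaps from below by $e^{-CL^2}$ on almost every surface. We know of no earlier result on the spacing distribution in the range $(\star)$.\\

Theorem \ref{main} follows from the convergence of the whole local process.

\begin{theorem}\label{main-2}
Assume $(\star)$. Let $E_1,\dots,E_m$ be disjoint bounded intervals and let $j_1,\dots,j_m\ge0$ be integers. Denote by $p(X)$ the proportion of $y\in[0,U(L)]$ such that $\#\{n;\ \xi_n\in y+E_i\}=j_i$ for every $i$. Then for all $\eta>0$,
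\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \left|p(X)-\prod_{i=1}^me^{-|E_i|}\frac{|E_i|^{j_i}}{j_i!}\right|<\eta\right)=1.\]
\end{theorem}

Rudnick \cite[Section 1.3]{Rud26} suggests that on a generic surface, the prime geodesic theorem should hold for norms $e^{\ell}$ in intervals as short as $[t,t+t^{\eta}]$, for any $\eta>0$. The estimate of Wu and Xue \cite[Theorem 1]{WX22b} for random surfaces reaches intervals of size $g\,t^{3/4+\eta}$. For almost all intervals we obtain the best possible range. Write $Z(y,H)=\#\{n;\ y<\xi_n\le y+H\}$.

\begin{theorem}\label{mt-short}
Assume $(\star)$, and let $H\to\infty$ with $H=o(U(L))$. Then for all $\eta>0$,
\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \frac1{U(L)}\int_0^{U(L)}\left|\frac{Z(y,H)}{H}-1\right|dy<\eta\right)=1.\]
\end{theorem}

\noindent In terms of norms near $t$, these intervals have size about $2H\ln t$. By Theorem \ref{main-2} the conclusion fails for fixed $H$.

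\subsection*{Strategy on the proof of Theorem \ref{main-2}.} We place a window of size comparable to the mean spacing at a random position near $L$, and count $k$-tuples of geodesics with lengths in it. After discarding atypical geodesics, this count splits as $\mathrm{I}+\mathrm{II}$.

Term I counts the tuples in which each geodesic has a point far from the others. For each member we find a simple closed geodesic of length $O(\ln g)$ that crosses it once and misses the others. Twisting along this curve preserves the Weil-Petersson measure, moves one length and fixes the rest. In this way the $k$ windows can be enlarged, one at a time, to a size at which the prime geodesic theorem applies (see Proposition \ref{transport}). This step is in the spirit of Wegner's estimate \cite{Weg81} and of switching arguments for random regular graphs \cite{MWW04}.

Term II is the hard part. Here two of the geodesics run side by side for a long time, as the orbit pairs of Sieber and Richter \cite{SR01} do, and a single twist may move both lengths. We need to bound the number of such companions. The same kind of multiplicity problem arises in the work of Wu and Xue \cite{WX22} on the first eigenvalue. They show that a surface $Y$ with geodesic boundary carries at most
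\[c(\eps_1,|\chi(Y)|)\cdot e^{T-\frac{1-\eps_1}2\ell(\partial Y)}\]
filling geodesics of length at most $T$ \cite[Theorem 4]{WX22}. A filling geodesic is forced through the thin parts of $Y$, and forced length is removed from the exponent. Their constant depends on the topology of $Y$, which is unbounded in our range. We prove an analogous bound stated directly in terms of the forced length. Its proof is in Section \ref{sec-new}.

\begin{theorem}[\bf Key Counting]\label{count}
There is a universal constant $C$ with the following property. Let $g\ge3$ and $X\in\M_g$ with $\sys(X)\ge1/\ln g$. Let $R\ge12$, $1\le b\le R/4$ and $J\ge1$. Let $\Gamma$ be a finite family of closed geodesics such that each ball of radius $R$ in $\H$ meets at most $J$ of their lifts. Then for $0\le\Lambda\le T$, there are at most
\[g\,e^{R/2}\left(CJRe^{b}\ln^2g\right)^{\frac{2T}R+2}\cdot e^{T-\Lambda}\]
primitive closed geodesics of length at most $T$ that spend time at least $\Lambda$ within distance $b$ of $\Gamma$.
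\end{theorem}

By Theorem \ref{count}, a typical geodesic has only $e^{o(L)}$ companions that follow it almost everywhere. A weak separation of lengths then suffices to rule them out. We obtain it from a short simple curve whose intersection numbers with the two geodesics are bounded and different (see Proposition \ref{curves}).

\subsection*{Notations.} Unless stated otherwise, geodesics in $X$ are closed, primitive and unoriented. We assume $(\star)$ and that $g$ is large. Constants $C$ may depend on $\eps$ and on other fixed parameters, such as the size of a tuple. We write $f\preceq f'$ if $f\le(\ln g)^Cf'$. Note that $g^C=e^{o(L)}$. We fix
\[\kappa=\frac{\eps}{100},\qquad R=\kappa\ln g,\qquad r=\sqrt{\ln g},\qquad J=\lceil 4/\eps\rceil,\qquad\tau=g^{-200},\qquad h=\frac\tau3.\]

\subsection*{Plan of the paper.} Sections \ref{sec-pre}, \ref{sec-count} and \ref{sec-twist} describe typical surfaces, typical geodesics and the effect of small twists. Term I is computed in Section \ref{sec-easy}. In Section \ref{sec-main} we bound Term II and deduce Theorems \ref{main}, \ref{main-2} and \ref{mt-short}. Two geometric results, Theorem \ref{count} and Proposition \ref{curves}, are assumed until Section \ref{sec-new}, where they are proved.

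\section{Preliminaries}\label{sec-pre}

\subsection{The twist flow} For a simple closed curve $\beta$, let $X^\beta_t$ be the marked surface obtained from $X$ by twisting a distance $t$ along $\beta$. This does not change the length of $\beta$ or of any curve disjoint from $\beta$. By Wolpert \cite{Wol82} the twist flow preserves the Weil-Petersson volume, and it commutes with the stabilizer of $\beta$ in the mapping class group. We unfold each orbit of $\beta$ to the quotient of Teichm\"uller space by this stabilizer, as in \cite{Mir07}. This gives, for every $t$,
\begin{equation}\label{inv}
\EW\sum_{\beta,\Gamma}\Phi(X,\beta,\Gamma)=\EW\sum_{\beta,\Gamma}\Phi(X^\beta_t,\beta,\Gamma).
\end{equation}
Here $\beta$ runs over simple closed curves, $\Gamma$ runs over tuples of closed curves, and $\Phi\ge0$ is any Borel function invariant under the mapping class group.

Suppose that $\beta$ cuts a geodesic $\gamma$ into $n=i(\beta,\gamma)\ge1$ arcs of lengths $l_1,\dots,l_n$, with crossing angles $\theta_i\in(0,\pi)$ measured counterclockwise from $\gamma$. The twist inserts a translation along $\beta$ at each crossing (e.g.\ see \cite{Ker83}). With the appropriate sign convention for $t$,
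\begin{equation}\label{trace}
2\cosh\frac{\ell_\gamma(X^\beta_t)}2=\tr\prod_{i=1}^n\begin{pmatrix}e^{l_i/2}&0\\0&e^{-l_i/2}\end{pmatrix}\left(e^{t/2}P_i+e^{-t/2}(\mathrm{Id}-P_i)\right),
\end{equation}
where $P_i$ is the orthogonal projection onto the vector $(\cos\frac{\theta_i}2,\sin\frac{\theta_i}2)$. For $n=1$ this reads
\begin{equation}\label{trace-1}
\cosh\frac{\ell_\gamma(X^\beta_t)}2=\cosh\frac{\ell_\gamma}2\cosh\frac t2+\sinh\frac{\ell_\gamma}2\sinh\frac t2\cos\theta,
\end{equation}
so the derivative of $\ell_\gamma$ along the flow is $\cos\theta$.

\subsection{Good surfaces} Our conditions carry a level $a\in[1,2]$ and become stronger as $a$ increases. This leaves room for small deformations. When no level is mentioned, it is $1$.

\begin{def*}
A surface $X\in\M_g$ is \emph{$a$-good} if $\lambda_1(X)\ge\frac{2+a}{24}$, $\sys(X)\ge\frac a{\ln g}$, and
\begin{equation}\label{few}
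N(X,u)\le a^{-1}g^{\kappa/100}e^u\quad\text{for }0\le u\le300a\ln g.
\end{equation}
\end{def*}

\begin{lemma}\label{typ}
The probability that $X$ is $2$-good tends to $1$.
\end{lemma}

\begin{proof}
With probability tending to $1$, we have $\lambda_1>\frac16$ by \cite[Theorem 1]{WX22} or \cite{LW21}, and $\sys\ge2/\ln g$ by \cite[Theorem 4.2]{Mir13}. Fix $\alpha>0$. By \cite[Theorem 4(1)]{WX22b}, with probability tending to $1$ at least half of the geodesics of length at most $\alpha\ln g$ are simple and non-separating. (This is where the filling count of \cite{WX22} enters.) The expected number of the latter is
\[\frac1{2V_g}\int_0^{\alpha\ln g}V_{g-1,2}(x,x)\,x\,dx\le C\int_0^{\alpha\ln g}\rho(x)\,dx\le Cg^\alpha,\]
by Mirzakhani's integration formula and the volume bounds recalled in \cite[Section 4]{WX22}. Hence $N(X,\alpha\ln g)\le g^\alpha\ln g$ with probability tending to $1$. Applying this to the positive multiples $\alpha\le601$ of $\kappa/200$ gives \eqref{few}.
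\end{proof}

Write the eigenvalues in $(0,\frac14]$ as $s_j(1-s_j)$ with $s_j\ge\frac12$. By \cite[Theorem 2]{WX22b}, for every $X\in\M_g$ and $u\ge1$,
\[2N(X,u)=\Li(e^u)+\sum_j\Li(e^{s_ju})+O\left(g\,e^{5u/6}\left(1+\max\{0,-\ln\sys(X)\}\right)\right)\]
with a universal constant. The sum has fewer than $2g$ terms \cite{OR09}, and $s_j\le\frac78$ if $X$ is good. So on a good surface,
\begin{equation}\label{pgt}
N(X,u)=U(u)+O(g^2e^{7u/8}).
\end{equation}
In particular, for $x\in[L,L+1]$ the interval $[x-\frac h2,x+\frac h2]$ contains $(1+o(1))h\rho(x)$ lengths.

\subsection{Orbit points} Let $X=\H/G$ have systole at least $1/\ln g$. Let $\sN\subset\H$ be the preimage of a maximal $1$-separated subset of $X$; we call its elements \emph{net points}. Every point of $\H$ is within $1$ of a net point, and distinct net points are at least $1/\ln g$ apart. Thus $|\sN/G|\le Cg\ln^2g$, and the number of net points in a set is at most $C\ln^2g$ times the area of its $1$-neighborhood. Put
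\begin{align*}
n(x,y;s)&=\#\{A\in G;\ d(x,Ay)\le s\},\\
n^*(y;s)&=n(y,y;s)-1,\qquad\psi(s)=\max\{g^{-1},e^{-s/8}\}.
\end{align*}

\begin{lemma}\label{orbit}
Let $X$ be good.
\begin{enumerate}
\item For all $x,y$ and $s\ge0$, we have $n(x,y;s)\preceq e^s\psi(s)$. If $s\ge10\ln g$, then also $n(x,y;s)\ge e^s/Cg$.
\item For $0\le s\le290\ln g$, we have $\sum_{y\in\sN/G}n^*(y;s)\preceq g^{\kappa/100}e^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $T_s$ be the operator on $L^2(X)$ with kernel $n(x,y;s)$. It multiplies an eigenfunction by the integral of the corresponding spherical function over a ball of radius $s$. For eigenvalues at least $\frac18$, the spherical function is $O(e^{-u/8})$ at radius $u$. So $T_s$ has norm $O(e^{7s/8})$ on functions of mean zero. Let $\iota=1/(2\ln g)$, and let $f_x$ be the uniform probability density on $B(x,\iota)$, so that $\|f_x\|_2\le C\ln g$. Then
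\[\langle T_{s-2\iota}f_x,f_y\rangle\le n(x,y;s)\le\langle T_{s+2\iota}f_x,f_y\rangle.\]
Each side equals the area of the ball of radius $s\mp2\iota$ divided by $\area(X)$, up to $O(e^{7s/8}\ln^2g)$. This proves (1).

For (2), the sum is $\preceq\int_Xn^*(z;s+1)\,dz$. A conjugacy class of translation length $l\le s+1$ contributes at most
\[2l\,\frac{\sinh((s+1)/2)}{\sinh(l/2)}\preceq e^{(s-l)/2}\]
to this integral. By \eqref{few} and the systole bound, the number of classes with $l\le u$ is $\preceq g^{\kappa/100}e^u$. Summing over unit intervals of $l$ gives (2).
\end{proof}

\section{Counting closed geodesics}\label{sec-count}

In this section we show that a typical geodesic of length about $L$ rarely comes near itself. Related estimates for geodesics on expander surfaces appear in \cite{DS23}.

\begin{def*}
A geodesic $\gamma$ is \emph{$a$-good} if $|\ell_\gamma-L|\le4/a$ and the following hold.
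\begin{itemize}
\item[(C1)] Each ball of radius $aR$ in $\H$ meets at most $J$ lifts of $\gamma$.
\item[(C2)] $d(\sigma,A\sigma)>aR$ for every segment $\sigma$ of length $100a\ln g$ in a lift and every $A\in G\setminus\{1\}$.
\item[(C3)] No segment of length $10a^{-1}\ln g$ in a lift lies within $aR$ of another lift.
\item[(C4)] In one period of a lift, the points within $aR$ of another lift have measure at most $L/(a\ln g)$.
\end{itemize}
\end{def*}

\begin{proposition}\label{most}
On a good surface, all but $o(e^L/L)$ of the geodesics with $|\ell_\gamma-L|\le2$ are $2$-good.
\end{proposition}

\begin{proof}
Let $c:\R\to\H$ be a unit speed lift of $\gamma$, let $\ell=\ell_\gamma$, and let $A_\gamma\in G$ satisfy $A_\gamma c(s)=c(s+\ell)$. We count the possibilities for $A_\gamma$ up to conjugation. In each step, $y$ is a net point within $1$ of $c(s)$.

\emph{Step 1.} We first impose (C2) in a stronger form:
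\begin{equation}\label{C2}
d(c(s+w),Ac(s))>10R\quad\text{for all }s,\ |w|\le200\ln g,\ A\ne1.
\end{equation}
If this fails, we may take $w\ge0$ after replacing $A$ by $A^{-1}$. Then
\[d(y,Ay)\le w+10R+2,\qquad d(y,A^{-1}A_\gamma y)\le\ell-w+10R+2.\]
We sum over $y\in\sN/G$ and the integer part of $w$. Using Lemma \ref{orbit}(2) for $A$ and Lemma \ref{orbit}(1) for $A^{-1}A_\gamma$, the number of such $\gamma$ is
\[\preceq g^{\kappa/100-1}e^{L+20R}\le g^{-\eps/2}e^L/L.\]
From now on $\gamma$ satisfies \eqref{C2}.

\emph{Step 2.} Let $m_j(\gamma)$ be the measure of those $s\in[0,\ell)$ for which at least $j$ other lifts come within $5R$ of $c(s)$. For such $s$, there are times $s=s_0\le\dots\le s_{j+1}=s+\ell$ and distinct elements $A_0=1,A_1,\dots,A_{j+1}=A_\gamma$ with $d(c(s_i),A_ic(s))\le5R$. By \eqref{C2}, each gap $s_{i+1}-s_i$ exceeds $200\ln g$. Also
\[d(y,A_i^{-1}A_{i+1}y)\le s_{i+1}-s_i+10R+2.\]
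There are $O(L^j)$ choices for the integer parts of the gaps. The data $(y,A_1,\dots,A_{j+1})$ determine $\gamma$, and they confine $s$ to an interval of length $2$. So Lemma \ref{orbit}(1) gives, for $1\le j\le J$,
\[\sum_\gamma m_j(\gamma)\preceq g\cdot L^j\cdot\frac{e^{L+10R(j+1)}}{g^{j+1}}\le e^Lg^{-j\eps/2}.\]
If (C4) fails at level $2$, then $m_1(\gamma)>L/(2\ln g)$. If (C1) fails at level $2$, then $m_J(\gamma)\ge1$. Since $J\eps/2\ge2$, each of these occurs for only $o(e^L/L)$ geodesics.

\emph{Step 3.} Suppose that $c([s,s+w])$, where $w=5\ln g$, lies within $2R$ of a lift $A^{-1}c\ne c$. Then $Ac(s)$ and $Ac(s+w)$ are within $2R$ of points $c(s_1)$ and $c(s_2)$, with $\big||s_1-s_2|-w\big|\le4R$. We may assume $s_1\in[s,s+\ell)$. By \eqref{C2}, the interval between $s_1$ and $s_2$ lies in $(s+w,s+\ell)$. The two remaining gaps in $[s+w,s+\ell]$ have total length at most $\ell-2w+4R$.

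Choose in turn $y$, a net point near $c(s+w)$, the order of $s_1$ and $s_2$, the integer parts of the gaps, $A$, and $A_\gamma$. The number of choices is
\[\preceq g\cdot e^w\cdot L^2\cdot e^{L-2w+8R}\le g^{-3/2}e^L.\]
This proves (C3) for all but $o(e^L/L)$ geodesics.
\end{proof}

\begin{def*}
Let $\Gamma$ be a family of geodesics. We say that $\gamma$ is \emph{$a$-free from $\Gamma$} if some ball of radius $20ar$, centered on a lift of $\gamma$, meets no other lift of $\gamma$ and no lift of a member of $\Gamma$. We denote by $O_b(\gamma,\Gamma)$ the time that $\gamma$ spends within distance $b$ of $\Gamma$.
\end{def*}

A member of $\Gamma$ is never free from $\Gamma$. By (C4), if $\gamma$ is good and is not $a$-free from $\Gamma$, then
\begin{equation}\label{nonfree}
O_{40r}(\gamma,\Gamma)\ge L-4-L/\ln g=L-o(L).
\end{equation}
Applying Theorem \ref{count} with $b=50r=o(R)$ and $T=L+4$, and using (C1), we obtain the following.

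\begin{proposition}\label{over}
Let $X$ be good and let $\Gamma$ consist of a bounded number of good geodesics. At most $e^{L-\Lambda+o(L)}$ geodesics $\gamma$ of length at most $L+4$ satisfy $O_{50r}(\gamma,\Gamma)\ge\Lambda$. In particular, at most $e^{o(L)}$ good geodesics fail to be $a$-free from $\Gamma$.
\end{proposition}

The curves along which we twist are supplied by the next result, proved in Section \ref{sec-new}. Set $J_1=24J/\kappa$, which depends only on $\eps$.

\begin{proposition}\label{curves}
Let $X$ and $\gamma$ be good.
\begin{enumerate}
\item Suppose that $\gamma$ is free from a family $\Gamma$ of boundedly many good geodesics. Then some simple geodesic $\beta$ with $\ell_\beta\le53\ln g$ is disjoint from $\Gamma$ and crosses $\gamma$ exactly once, at an angle $\theta$ with $|\cos\theta|\ge0.9$.
\item Suppose that $\gamma'\ne\gamma$ is good. Then there is a simple geodesic $\beta$ with $\ell_\beta\le53\ln g$ such that $i(\beta,\gamma)$ and $i(\beta,\gamma')$ are different and at most $J_1$.
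\end{enumerate}
\end{proposition}

\section{Small twists}\label{sec-twist}

We call a twist \emph{small} if it is along a simple geodesic of length at most $60\ln g$ and by a distance at most $2\tau$. Such a geodesic has a collar of width at least $g^{-30}$ \cite[Theorem 4.1.1]{Bus92}. Spreading the twist over the collar gives a $K$-bi-Lipschitz map in the homotopy class of the marking, with
\begin{equation}\label{K}
K\le1+g^{-160}.
\end{equation}

\begin{lemma}\label{stable}
Fix $1\le a'<a\le2$, and let $X'$ be obtained from $X$ by a small twist. If $X$ is $a$-good, then $X'$ is $a'$-good. A geodesic that is $a$-good on $X$ is $a'$-good on $X'$. If it is also $a$-free from $\Gamma$ on $X$, then it is $a'$-free from $\Gamma$ on $X'$. Finally, for a good geodesic $\gamma$, the value of $O_{50r}(\gamma,\Gamma)$ on $X'$ is at least $1-o(1)$ times the value of $O_{40r}(\gamma,\Gamma)$ on $X$.
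\end{lemma}

\begin{proof}
Lengths change by a factor of at most $K$, and $\lambda_1$ by a factor of at most $K^4$. This proves the first claim. Lift the map to $\phi:\H\to\H$. By the Morse lemma, the image of a lift $c$ of any closed geodesic is at Hausdorff distance $O(1)$ from the corresponding lift $c'$ for $X'$. Suppose that the geodesic has length $\ell\le L+4$ on $X$ and $\ell'$ on $X'$. Since $(K-1)\ell\le1$, the map $\phi$ changes distances along one period by $O(1)$. Hence, for a suitable origin,
\[d\big(\phi(c(s)),c'(s\ell'/\ell)\big)=O(1)\quad\text{for all }s.\]
So all radii and segment lengths in the definitions change by $O(1)$, and measures of sets of times change by the factor $\ell'/\ell$. The change of level absorbs both.
\end{proof}

A \emph{configuration} $(X;\gamma,\Gamma)$ consists of a surface, a geodesic, and a tuple of geodesics of fixed size. Sets of configurations are understood to be Borel and invariant under the mapping class group. For such a set $\sA$ and an interval $I$, let $\E[\sA;I]$ be the Weil-Petersson expected number of configurations of $\sA$ on $X$ with $\ell_\gamma\in I$.

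\begin{proposition}\label{transport}
Fix $a>1$. Suppose that in each configuration of $\sA$, the surface and all geodesics are $a$-good, and $\gamma$ is $a$-free from $\Gamma$. Suppose that $\sB$ contains every configuration obtained from one of $\sA$ by a small twist along a curve disjoint from $\Gamma$. If the intervals $I$ and $I'$ lie in a common interval of length $h$, then
\[\frac{\E[\sA;I]}{|I|}\le(1+o(1))\frac{\E[\sB;I']}{|I'|},\]
uniformly in $\sA,\sB,I$ and $I'$.
\end{proposition}

\begin{proof}
Let $\beta$ run over the simple curves that are disjoint from $\Gamma$ and cross $\gamma$ once, and let $\theta$ be the crossing angle. Suppressing $\gamma$ and $\Gamma$ from the notation, set
\[w(X,\beta)=(60\ln g-\ell_\beta)_+\left(|\cos\theta|-\tfrac12\right)_+,\qquad D(X)=\sum_\beta w(X,\beta).\]
By Proposition \ref{curves}(1), $D\ge1$ on $\sA$.

We check that these weights are almost constant. Let $\gamma^\pm$ be the two Dehn twists of $\gamma$ about $\beta$. Taking $t=\pm\ell_\beta$ in \eqref{trace-1} gives
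\[\cos\theta=\frac{\cosh(\ell_{\gamma^+}/2)-\cosh(\ell_{\gamma^-}/2)}{2\sinh(\ell_\gamma/2)\sinh(\ell_\beta/2)},\qquad\cosh\frac{\ell_{\gamma^\pm}}2\le2\cosh\frac{\ell_\gamma}2\cosh\frac{\ell_\beta}2.\]
Apply any small twist to a configuration of $\sA$. Both surfaces are good, so each has at most $g^{61}$ geodesics of length at most $60\ln g$. For such curves $\beta$, \eqref{K} and the systole bound show that $\ell_\beta$ and $\cos\theta$ change by at most $g^{-150}$. So each $w$ changes by at most $g^{-149}$, and $D$ changes by at most $g^{-80}$.

Define
\[\Psi(X,\beta)=\one_\sA\cdot\frac{w(X,\beta)}{D(X)}\cdot\frac{\one_I(\ell_\gamma(X))}{|I|},\]
so that $\E[\sA;I]/|I|=\EW\sum_{\gamma,\Gamma,\beta}\Psi$. Where $\Psi\ne0$, the function $t\mapsto\ell_\gamma(X^\beta_t)$ has derivative of absolute value at least $\frac13$ on $[-\tau,\tau]$, so its image covers $I'$. Therefore
\[\int_{-\tau}^{\tau}|\cos\theta(X^\beta_t)|\,\frac{\one_{I'}(\ell_\gamma(X^\beta_t))}{|I'|}\,dt=1.\]
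Insert this identity and apply \eqref{inv} for each $t$:
\[\frac{\E[\sA;I]}{|I|}=\EW\sum_{\gamma,\Gamma}\frac{\one_{I'}(\ell_\gamma(X))}{|I'|}\sum_\beta\int_{-\tau}^\tau|\cos\theta(X)|\,\Psi(X^\beta_{-t},\beta)\,dt.\]

Suppose that the last integral is nonzero. Then $(X;\gamma,\Gamma)\in\sB$, the surface $X$ is good, and $\ell_\beta\le60\ln g$. Also $\cos\theta(X^\beta_{-t})=(1+o(1))\cos\theta(X)$ for $|t|\le\tau$. So $\ell_\gamma(X^\beta_{-t})$ lies in $I$ for a set of times of measure at most $(1+o(1))|I|/|\cos\theta(X)|$. It follows that the sum over $\beta$ is at most
\[(1+o(1))\frac{D(X)+g^{61}g^{-149}}{\max\{1,D(X)-g^{-80}\}}\le1+o(1).\qedhere\]
\end{proof}

For two geodesics neither of which is free from the other, we use a weaker estimate. Small values of trace polynomials were used for a similar purpose in \cite{DJ16}. What matters here is that the degree is bounded.

\begin{lemma}\label{small}
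Let $X$, $\gamma$ and $\gamma'$ be good. Let $\beta$ be simple with $\ell_\beta\le60\ln g$, and suppose that $i(\beta,\gamma)$ and $i(\beta,\gamma')$ are different and at most $J_1$. Then for $0<\delta<1$,
\[\big|\{t\in[0,\tau];\ |\ell_\gamma(X^\beta_t)-\ell_{\gamma'}(X^\beta_t)|\le\delta\}\big|\le g^{61}\delta^{1/2J_1}.\]
\end{lemma}

\begin{proof}
By symmetry we may assume $n=i(\beta,\gamma)>i(\beta,\gamma')$. We first bound the crossing angles from below. Suppose that lifts of $\gamma$ and $\beta$ cross at $p$ with acute angle $\vartheta$. Let $p'$ be the point at distance $\ell_\beta$ from $p$ on the lift of $\gamma$. One of the two primitive translations $A$ along the lift of $\beta$ satisfies $d(p',Ap)\le\vartheta\sinh\ell_\beta$. By (C2) this distance exceeds $1$. So $\sin\theta_i\ge g^{-60}$ in \eqref{trace}, and $\cos(\theta_i/2)\ge g^{-60}/2$.

Put $z=e^{t/2}$. By \eqref{trace},
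\[Q(z)=z^n\left(2\cosh\frac{\ell_\gamma(X_t^\beta)}2-2\cosh\frac{\ell_{\gamma'}(X_t^\beta)}2\right)\]
is a polynomial of degree $2n$, and only $\gamma$ contributes to its leading coefficient. The matrices $P_i$ have nonnegative entries, so this coefficient is at least
\[e^{\ell_\gamma/2}\prod_i\cos^2\frac{\theta_i}2\ge e^{\ell_\gamma/2}(2g^{60})^{-2n}.\]
On the set in question, $|Q(z)|\le C\delta e^{\ell_\gamma/2}$. Factoring $Q$ shows that $z$ is within $2g^{60}(C\delta)^{1/2n}$ of one of its $2n$ roots. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main-2}--the main term}\label{sec-easy}

We use two windows, so as to control the variance of $p(X)$ as well as its mean. Let $y_1,y_2$ be uniform on $[U(L),U(L+1)]$, independent of each other and of $X$. We write $\E$ for the expectation over $(X,y_1,y_2)$. The points $x_\nu=U^{-1}(y_\nu)$ have bounded density on $[L,L+1]$. Fix $M>0$, and put
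\[W_\nu=U^{-1}([y_\nu-M,y_\nu+M]),\qquad I'_\nu=[x_\nu-\tfrac h2,x_\nu+\tfrac h2]\supset W_\nu.\]
Then $|W_\nu|\le\delta$, where $\delta=CLe^{-L}$. A given number lies in $W_\nu$ with probability $O(\delta)$ and in $I'_\nu$ with probability $O(h)$.

If $X$ is $\frac32$-good, let $\sW$ be the set of $\frac32$-good geodesics with length in $W_1\cup W_2$. Otherwise let $\sW$ be empty.

Fix $k\ge1$, intervals $E_1,\dots,E_k\subset[-M,M]$ of positive length, and indices $\nu(i)\in\{1,2\}$. Set $I_i=U^{-1}(y_{\nu(i)}+E_i)$. Call a $k$-tuple \emph{$a$-regular} if $X$ is $a$-good and each entry is $a$-good and $a$-free from the other entries. We split
\begin{equation}\label{split}
\#\{(\gamma_1,\dots,\gamma_k)\in\sW^k\text{ distinct};\ \ell_{\gamma_i}\in I_i\text{ for all }i\}=\mathrm I+\mathrm{II},
\end{equation}
where Term I counts the $\frac32$-regular tuples and Term II counts the others.

\subsection{The expected value of Term I}

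\begin{proposition}\label{I}
As $g\to\infty$, we have $\E[\mathrm I]\to\prod_{i=1}^k|E_i|$.
\end{proposition}

\begin{proof}
Fix $y_1,y_2$. Let $m(a)$ be the expected number of $a$-regular tuples with $\ell_{\gamma_i}\in I_i$, divided by $\prod_i\rho(x_{\nu(i)})|I_i|$. Define $m'(a)$ in the same way with $I'_{\nu(i)}$ in place of $I_i$.

We change the $k$ intervals one at a time by Proposition \ref{transport}, lowering the level slightly at each step. This is allowed by Lemma \ref{stable}, because each twist leaves the other $k-1$ lengths unchanged. Doing it in both directions and then using \eqref{pgt}, we get
\[m'(2)\le(1+o(1))\,m(\tfrac32)\le(1+o(1))\,m'(\tfrac54)\le1+o(1),\]
uniformly in $y_1,y_2$. Since $\rho(x_{\nu(i)})|I_i|=(1+o(1))|E_i|$, it remains to show that the average of $m'(2)$ over $y_1,y_2$ is at least $1-o(1)$.

Let $X$ be $2$-good. By Proposition \ref{most}, the number of geodesics with length in $I'_\nu$ that are not $2$-good has average $o(he^L/L)$ over $y_\nu$. So, outside a set of $(y_1,y_2)$ of probability $o(1)$, each $I'_\nu$ contains the lengths of $(1+o(1))h\rho(x_\nu)$ geodesics that are $2$-good. Given $k-1$ entries of a tuple, Proposition \ref{over} leaves only $e^{o(L)}=o(he^L/L)$ choices of the remaining entry that are not $2$-free from them. Hence all but a fraction $o(1)$ of the tuples of these geodesics are $2$-regular. Lemma \ref{typ} finishes the proof.
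\end{proof}

\subsection{An upper bound for the moments of $|\sW|$}

\begin{lemma}\label{crude}
For each fixed $k$, we have $\E[|\sW|^k]\le e^{o(L)}$.
\end{lemma}

\begin{proof}
If $X$ is $a$-good, let $S_j(a)$ be the number of sequences of $j$ geodesics that are $a$-good, have lengths in $W_1\cup W_2$, and are each $a$-free from their predecessors. Otherwise put $S_j(a)=0$. Apply Proposition \ref{transport} to the last entry, replacing $W_\nu$ by $I'_\nu$, and bound the number of choices for that entry by \eqref{pgt}. For $1<a'<a$ this gives
\[\E[S_j(a)]\le C\,\frac\delta h\cdot\frac{he^L}{L}\cdot\E[S_{j-1}(a')]\le C\,\E[S_{j-1}(a')].\]
By induction, $\E[S_j(\frac32)]\le C$ for $j\le k$.

Given a tuple in $\sW^k$, go through its entries in order and select those that are $\frac32$-free from the entries already selected. The selected entries form a sequence counted by some $S_j(\frac32)$. By Proposition \ref{over}, this sequence leaves $e^{o(L)}$ choices for each unselected entry. So $|\sW|^k\le e^{o(L)}\sum_{j\le k}S_j(\frac32)$.
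\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{main-2} and \ref{mt-short}}\label{sec-main}

\subsection{An upper bound for Term II} Call an ordered pair of distinct geodesics $(\gamma,\gamma')$ \emph{linked} if $O_{40r}(\gamma,\gamma')\ge L/k$.

\begin{proposition}\label{linked}
There is a constant $c_1=c_1(\eps,k)>0$ such that the expected number of linked pairs in $\sW$ is at most $e^{-c_1L}$.
\end{proposition}

\begin{proof}
\emph{Case 1: $\gamma$ is $\frac32$-free from $\gamma'$.} Apply Proposition \ref{transport} to $\gamma$, replacing $W_\nu$ by $I'_\nu$. By Lemma \ref{stable}, we may take for $\sB$ the configurations in which $X$ and $\gamma'$ are good, $\ell_{\gamma'}\in W_1\cup W_2$, and $O_{50r}(\gamma,\gamma')\ge L/2k$. On a good surface, the number of choices for $\gamma'$ has average $O(\delta e^L/L)=O(1)$ over $y_1,y_2$. By Proposition \ref{over}, the expected number of pairs in this case is at most
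\[C\,\frac\delta h\,e^{L-L/2k+o(L)}=e^{-L/2k+o(L)}.\]

\emph{Case 2: $\gamma$ is not $\frac32$-free from $\gamma'$.} If $X$ is $\frac32$-good, let $\mathcal Q(X)$ be the set of all pairs of distinct $\frac32$-good geodesics with this property. Otherwise let it be empty. By \eqref{pgt} and Proposition \ref{over}, $|\mathcal Q(X)|\le e^{L+o(L)}$. A given pair lies in $\sW$ with probability at most
\[C\delta^2+C\delta\,\one\{|\ell_\gamma-\ell_{\gamma'}|\le\delta\},\]
the two terms corresponding to different windows and to the same window. The first term contributes $e^{-L+o(L)}$ in total.

For the second, let $\Phi(X,\beta,\gamma,\gamma')$ be the indicator that $(\gamma,\gamma')\in\mathcal Q(X)$, that $|\ell_\gamma-\ell_{\gamma'}|\le\delta$, and that $\beta$ is as in Proposition \ref{curves}(2). Since such a $\beta$ always exists, \eqref{inv} gives
\[\EW\#\{(\gamma,\gamma')\in\mathcal Q(X);\ |\ell_\gamma-\ell_{\gamma'}|\le\delta\}\le\EW\sum_{\beta,\gamma,\gamma'}\frac1\tau\int_0^\tau\Phi(X^\beta_t,\beta,\gamma,\gamma')\,dt.\]
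Fix $X$, and suppose that a triple contributes to the right side. By Lemma \ref{stable} and \eqref{nonfree}, the surface $X$ is good, and on it $\gamma$ and $\gamma'$ are good and $O_{50r}(\gamma,\gamma')\ge L-o(L)$. There are then $O(e^L)$ choices for $\gamma'$, at most $e^{o(L)}$ for $\gamma$ by Proposition \ref{over}, and at most $g^{61}$ for $\beta$. By Lemma \ref{small}, each triple contributes at most $\tau^{-1}g^{61}\delta^{1/2J_1}$. So the second term contributes at most
\[C\delta\cdot e^{L+o(L)}\cdot\delta^{1/2J_1}=e^{-L/2J_1+o(L)}.\qedhere\]
\end{proof}

\begin{proposition}\label{II}
As $g\to\infty$, we have $\E[\mathrm{II}]\to0$.
\end{proposition}

\begin{proof}
In a tuple counted by Term II, some entry is not $\frac32$-free from the other $k-1$. By \eqref{nonfree} it is linked to one of them. So Term II vanishes unless $\sW$ contains a linked pair, and it never exceeds $|\sW|^k$. The Cauchy-Schwarz inequality, Lemma \ref{crude} and Proposition \ref{linked} give $\E[\mathrm{II}]\le e^{o(L)}e^{-c_1L/2}$.
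\end{proof}

\subsection{Endgame for the proof of Theorem \ref{main-2}}

\begin{proof}[Proof of Theorem \ref{main-2}]
Choose $M$ so that $[-M,M]$ contains the given intervals. By Propositions \ref{I} and \ref{II}, the expectation of every count of the form \eqref{split} tends to the product of the lengths of its intervals. The event $W_1\cap W_2\ne\emptyset$ has probability $O(\delta)$, so by Cauchy-Schwarz and Lemma \ref{crude} it contributes $o(1)$ to these expectations. Outside this event, the counts \eqref{split} are the joint falling factorials of the $2m$ variables
\[\#\{\gamma\in\sW;\ U(\ell_\gamma)\in y_\nu+E_i\},\qquad\nu=1,2,\quad i=1,\dots,m.\]
By the method of moments, these variables converge in law to independent Poisson variables with means $|E_i|$.

By Lemma \ref{typ} and Proposition \ref{most}, with probability tending to $1$ the set $\sW$ contains every geodesic with length in $W_1\cup W_2$. So the same limit holds when all geodesics are counted.

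Let $p$ be the product in the statement, and let $p_L(X)$ be defined like $p(X)$ but with $y\in[U(L),U(L+1)]$. We have shown that $\EW[p_L]\to p$ and $\EW[p_L^2]\to p^2$. Hence $p_L\to p$ in probability. This applies equally to $L-1,\dots,L-j$ for any fixed $j$. Since $U(L-j)/U(L)\to e^{-j}$ and $j$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{mt-short}} Put $Y=U(L)$. We may assume that $X$ is good. Then by \eqref{pgt}, $N(X,L)=(1+o(1))Y$, and every interval in $[0,2Y]$ that contains no $\xi_n$ has length $o(Y)$.

\begin{proof}[Proof of Theorem \ref{main}]
Define
\[f(s)=\frac1Y\sum_{n\le N(X,L)}(\xi_{n+1}-\xi_n-s)_+.\]
Up to $o(1)$, this is the proportion of $y\in[0,Y]$ with $Z(y,s)=0$. So $f(s)\to e^{-s}$ in probability by Theorem \ref{main-2}. For $0<\zeta<s$,
\[\frac{f(s)-f(s+\zeta)}\zeta\le\frac{\#\{n\le N(X,L);\ \xi_{n+1}-\xi_n>s\}}Y\le\frac{f(s-\zeta)-f(s)}\zeta.\]
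Now let $g\to\infty$ and then $\zeta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-short}]
Write $|Z-H|=(Z-H)+2(H-Z)_+$. By \eqref{pgt}, the average of $Z(y,H)-H$ over $[0,Y]$ is at most $o(H)$. For fixed $s>0$,
\[(H-Z(y,H))_+\le s+\sum_{0\le j<\lfloor H/s\rfloor}(s-Z(y+js,s))_+.\]
The summands are bounded by $s$, and $js=o(Y)$. So each has the same average as $(s-Z(y,s))_+$, up to a uniform $o(1)$. By Theorem \ref{main-2}, this average converges in probability to the corresponding Poisson expectation, which is less than $\sqrt s$. Thus, with probability tending to $1$, the average of $|Z(y,H)/H-1|$ is at most $3/\sqrt s$. Since $s$ is arbitrary, we are done.
\end{proof}

\section{A counting result and a construction of simple geodesics}\label{sec-new}

\subsection{Proof of Theorem \ref{count}} In this subsection $R$ and $J$ are the parameters in the statement of the theorem.

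\begin{proof}[Proof of Theorem \ref{count}]
Let $\gamma$ be one of the geodesics to be counted, with length $\ell$ and lift $c$. Put $m=\lceil2T/R\rceil$. Averaging over $s$, we find an $s$ such that at least $m\Lambda/T$ of the points $c(s+j\ell/m)$, $1\le j\le m$, are within $b$ of a lift of $\Gamma$. Call these indices \emph{forced}. Choose net points $y_0,\dots,y_m$ with $y_j$ within $1$ of $c(s+j\ell/m)$ and $y_m=A_\gamma y_0$. Since $G$ acts freely, this sequence determines $\gamma$.

Up to the action of $G$, there are at most $Cg\ln^2g$ choices for $y_0$. There are at most $2^m$ choices for the set of forced indices. In all cases $y_j\in B(y_{j-1},\frac R2+2)$, which leaves at most $Ce^{R/2}\ln^2g$ choices. If $j$ is forced, then $y_j$ is also within $b+1$ of one of the at most $J$ lifts that meet $B(y_{j-1},R)$. The $1$-neighborhood of the set of such points has area at most $CJRe^b$, which leaves at most $CJRe^b\ln^2g$ choices. Hence the number of sequences is at most
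\[g\left(CJRe^b\ln^2g\right)^{m+1}\exp\left(\frac R2\,m\Big(1-\frac\Lambda T\Big)\right).\]
Since $Rm/2\le T+R/2$, the last factor is at most $e^{T-\Lambda+R/2}$.
\end{proof}

\subsection{A closing lemma} We now return to our standing parameters. The next lemma closes up a segment to a simple geodesic without creating new intersections.

\begin{lemma}\label{close}
Let $X$ be good, let $\Gamma$ be a family of boundedly many good geodesics, and let $c$ be a lift of one of them. Let $u,v\in\H$ be within $2r$ of $c$ and at distance more than $r$ from every lift of $\Gamma$. Assume $r\le d(u,v)\le23\ln g$. Then there is a simple geodesic $\beta$ with $\ell_\beta\le53\ln g$, having a lift $\tilde\beta$ such that:
\begin{enumerate}
\item $\tilde\beta$ passes within $r$ of $u$ and of $v$;
\item every lift of $\Gamma$ that separates $u$ from $v$ crosses $\tilde\beta$;
\item for $\gamma\in\Gamma$, the number $i(\beta,\gamma)$ equals the number of lifts of $\gamma$ that separate $u$ from $v$.
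\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=[u,v]$. It lies within $2r$ of a segment of $c$ of length at most $24\ln g$. So (C2) gives
\begin{equation}\label{emb}
d(\sigma,A'\sigma)>R/2\quad\text{for all }A'\ne1.
\end{equation}
In particular $d(v,Gu)\ge r$. Put $S=30\ln g$ and $r'=r/10$. By Lemma \ref{orbit}(1), at least $e^S/Cg$ elements $A\in G$ satisfy $d(v,Au)\le S$. We claim that for all but $o(e^S/g)$ of them, the segment $\pi=[v,Au]$ has the following properties.
\begin{itemize}
\item[(a)] It meets no lift of $\Gamma$.
\item[(b)] Each point of $\pi$ at distance at least $r'$ from both ends is at distance more than $1$ from $G\sigma$.
\item[(c)] It projects injectively to $X$.
\end{itemize}
Note that $e^{-\eta r}$ is smaller than every negative power of $\ln g$, for any fixed $\eta>0$.

\emph{Property (a).} Suppose that a point of $\pi$ lies on a lift of $\Gamma$. By symmetry we may assume that it is nearer to $v$ than to $Au$. Let its distance from $v$ lie in $(j-1,j]$, where $j$ is an integer, so that $r\le j\le S/2+1$. Let $y$ be a net point within $1$ of it.

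The ball $B(v,j+1)$ is covered by $C\max\{1,e^{j-R}\}$ balls of radius $R-2$. Indeed, for $j\ge R-3$ one can take the centers to be $1$-dense in $B(v,j+4-R)$. By (C1), each of these balls contains $\preceq1$ net points within $1$ of a lift of $\Gamma$. So there are $\preceq e^{j-r}$ choices for $y$. Given $y$, Lemma \ref{orbit}(1) leaves $\preceq e^{S-j}/g$ choices for $A$. The total is $\preceq e^{S-r}/g$.

\emph{Property (b).} We argue in the same way, now with $j\ge r'$ and with $y$ within $2$ of $G\sigma$. Such net points lie in $\preceq1$ orbits. By Lemma \ref{orbit}(1), each orbit has $\preceq e^{j}\psi(j)$ points in $B(v,j+1)$. The total is $\preceq e^{S-r'/8}/g$.

\emph{Property (c).} Suppose that $z$ and $A'z$ lie on $\pi$ in this order, with $A'\ne1$. They cut $\pi$ into three pieces. Bound the lengths of the pieces from above by integers $j_1,j_2,j_3$ with sum $\lceil S\rceil+3$. We have $d(v,A'v)\le2j_1+j_2$, $d(Au,A'Au)\le2j_3+j_2$ and $d(v,A'^{-1}Au)\le j_1+j_3$. So \eqref{emb} yields
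\begin{equation}\label{js}
2j_1+j_2\ge R/2,\qquad2j_3+j_2\ge R/2,\qquad j_1+j_3\ge r.
\end{equation}
Taking a net point $y$ within $1$ of $z$, we see that the number of such $A$ is at most $Ce^S\sum_{y\in\sN/G}f_1f_2f_3$, where
\[f_1=\frac{n(v,y;j_1+1)}{e^{j_1}},\qquad f_2=\frac{n^*(y;j_2+2)}{e^{j_2}},\qquad f_3=\frac{n(y,u;j_3+1)}{e^{j_3}}.\]
By Lemma \ref{orbit}, $f_i\preceq\psi(j_i)$ and $\sum_yf_2\preceq g^{\kappa/100}$. By counting net points in a ball, $\sum_yf_1\preceq1$ and $\sum_yf_3\preceq1$. One of the $j_i$ is at least $10\ln g$, and for that index $f_i\preceq1/g$. If it is $j_3$, then \eqref{js} gives $\max\{j_1,j_2\}\ge R/6$, so
\[\sum_yf_1f_2\preceq\min\{g^{\kappa/100}\psi(j_1),\psi(j_2)\}\le g^{\kappa/100-\kappa/48}\le g^{-\kappa/100}.\]
The case of $j_1$ is symmetric. If it is $j_2$, then
\[\sum_yf_1f_3\preceq\psi(\max\{j_1,j_3\})\le e^{-r/16}.\]
Summing over the $O(\ln^2g)$ triples $(j_1,j_2,j_3)$ proves the claim.

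Fix $A$ with (a), (b) and (c). By \eqref{emb}, the initial piece of $\pi$ of length $r'$ meets no translate of $\sigma$ other than $\sigma$. By (b) it does not run back along $\sigma$, so it meets $\sigma$ only at $v$. The same holds at the other end. Hence $\sigma\cup\pi$ projects to an embedded closed curve of length at most $53\ln g$.

Consider the broken line $P=\bigcup_{i\in\mathbb Z}A^i(\sigma\cup\pi)$. Its sides have length at least $10r'$. By (b), its angles are at least $1/\sinh r'$, so the Gromov product of two adjacent sides at their common vertex is at most $r'+C$. The local-to-global property of broken geodesics (e.g.\ see \cite[Chapter 5]{GH90}) now applies. It shows that $P$ is a quasi-geodesic, and that a segment joining two points of $P$ passes within $r'+C<r$ of every vertex between them. Thus $A$ is hyperbolic, and its axis $\tilde\beta$ satisfies (1). Since the closed curve is embedded, $A$ is primitive and $\tilde\beta$ projects to a simple geodesic $\beta$.

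By (a), a lift of $\Gamma$ can meet $P$ only on translates of $\sigma$. It meets $P$ at most once, because it stays at distance more than $r$ from the vertices. It shares no endpoint with $\tilde\beta$, since $\beta\notin\Gamma$. So it crosses $\tilde\beta$ if and only if it crosses exactly one of the segments $A^i\sigma$. This gives (2). Counting such lifts modulo $\langle A\rangle$ gives (3).
\end{proof}

\subsection{Proof of Proposition \ref{curves}} For Part (2) we use the four-point formula by which a geodesic current is recovered from intersection numbers, as in \cite{Ota90}.

\begin{proof}[Proof of Proposition \ref{curves}]
For Part (1), let $p$ be a point on a lift $c$ of $\gamma$ such that $B(p,20r)$ meets no other lift of $\gamma$ or of $\Gamma$. Take $q\in c$ with $d(p,q)=10r$. Let $u$ and $v$ lie at distance $2r$ from $c$ on the perpendiculars at $p$ and $q$, on opposite sides of $c$. They belong to $B(p,12r)$, so $c$ is the only lift separating them. Lemma \ref{close}, applied to $\Gamma\cup\{\gamma\}$, gives a curve $\beta$ with the required intersection numbers.

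The lift $\tilde\beta$ crosses $c$ and passes within $3r$ of $p$ and $q$. One of these two points is at least $5r$ from the crossing. So $\sin\theta\le\sinh3r/\sinh5r=o(1)$.

For Part (2), let $c$ be a lift of $\gamma$ and put $p_j=c(11j\ln g)$ for $j\in\mathbb Z$. Suppose that for every $j$, some lift $c_j'$ of $\gamma'$ passes within $2r$ of both $p_{j-1}$ and $p_{j+1}$. By convexity, $c_j'$ and $c_{j+1}'$ both pass within $2r$ of $p_j$ and $p_{j+1}$. So a segment of $c'_j$ of length $10\ln g$ lies within $4r$ of $c'_{j+1}$, and (C3) forces $c'_j=c'_{j+1}$. This common lift stays at bounded distance from $c$ and therefore equals $c$, contradicting $\gamma'\ne\gamma$.

Hence there are $p,q\in c$ with $d(p,q)=22\ln g$ such that no lift of $\gamma'$ meets both $B(p,2r)$ and $B(q,2r)$. By (C3), the only lift of $\gamma$ meeting both balls is $c$.

By (C1), the $r$-neighborhoods of the lifts of $\gamma$ and $\gamma'$ cover area $O(re^r)$ in each ball, while a half ball has area comparable to $e^{2r}$. So we can choose $u_\pm\in B(p,2r)$ and $v_\pm\in B(q,2r)$ at distance more than $r$ from all these lifts, with $u_+,v_+$ on one side of $c$ and $u_-,v_-$ on the other. Let $d_\gamma(u,v)$ be the number of lifts of $\gamma$ separating $u$ from $v$, and set
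\[\Delta_\gamma=d_\gamma(u_+,v_-)+d_\gamma(u_-,v_+)-d_\gamma(u_+,v_+)-d_\gamma(u_-,v_-).\]
If $\chi=\pm1$ on the two sides of a lift, then that lift contributes
\[\tfrac12\big(\chi(u_+)-\chi(u_-)\big)\big(\chi(v_+)-\chi(v_-)\big)\]
to $\Delta_\gamma$. This vanishes unless the lift meets both balls. Therefore $\Delta_\gamma=2$ and $\Delta_{\gamma'}=0$, so $d_\gamma(u,v)\ne d_{\gamma'}(u,v)$ for one of the four pairs $(u,v)$.

The segment $[u,v]$ is covered by at most $24/\kappa$ balls of radius $R$. So by (C1) both numbers are at most $J_1$. Lemma \ref{close}, applied to $\{\gamma,\gamma'\}$ and this pair, provides $\beta$.
\end{proof}

\end{document}
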